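\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\db}{\bar\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[An existence theorem for stable minimal surfaces]{An existence theorem for complete stable minimal surfaces in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension at least $8$ contains a complete stable minimal immersed disc tangent to any given $2$-plane. Hence Simons' instability theorem for the round sphere does not extend to complete surfaces, and the conjectured radius estimate for stable minimal discs under positive isotropic curvature fails already in $S^8$. The proof rests on Bochner-type formulas and a degree count for the normal bundle of a curve of genus $4$. With the help of twistor spinors we also show that $S^4$ contains no complete oriented stable minimal surface.
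\end{abstract}

\subjclass[2020]{53C42, 53A10, 53C27}
\maketitle

\section{Introduction}

Let $(M,g)$ be an $n$-dimensional Riemannian manifold and $X:\Sigma\to M$ a minimal immersion of a $k$-dimensional manifold. Denote by $\nabla^\perp$ the normal connection and by $\II_s$ the second fundamental form in the normal direction $s$. The second variation of volume is
\begin{equation}\label{Q}
Q(s)=\int_\Sigma |\nabla^\perp s|^2-|\II_s|^2-\sum_\alpha\langle R(s,e_\alpha)e_\alpha,s\rangle ,
\end{equation}
where $\{e_\alpha\}$ is an orthonormal tangent frame. We call $X$ \emph{stable} if $Q(s)\ge0$ for every normal field $s$ with compact support in the interior of $\Sigma$, and \emph{complete} if $X^*g$ is a complete metric.

Positive curvature of $M$ usually forces stable submanifolds to be small. Simons \cite{S} proved that the round sphere has no closed stable minimal submanifold, and Lawson and Simons \cite{LS} extended this to currents. In a $3$-manifold with scalar curvature at least $\sigma>0$, every point of a two-sided stable minimal surface lies within distance $C/\sqrt\sigma$ of the boundary, by Schoen and Yau \cite{SY}. In higher codimension the relevant condition is positive isotropic curvature. Under it Micallef and Moore \cite{MM} showed that minimal two-spheres are unstable, and Fraser \cite{F} showed that minimal tori become unstable on finite covers. Fraser and Schoen \cite{FS} bounded the systole of stable tori. For closed surfaces of arbitrary genus and sharp systolic estimates, see the recent work of Li and Wang \cite{LW}.

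The analogue of the Schoen--Yau estimate has been conjectured in connection with Gromov's problems on positive isotropic curvature (see \cite{G2,F,RW,CW}). It reads:
\begin{quote}
$(*)$ If the isotropic curvature of a closed manifold $M$ is at least $\sigma>0$ and $\Sigma$ is a compact stable minimal disc in $M$, then $\operatorname{dist}_\Sigma(x,\partial\Sigma)\le C/\sqrt\sigma$ for all $x\in\Sigma$.
\end{quote}
The most basic case is the round sphere, where one asks whether Simons' theorem holds for complete noncompact surfaces. His test fields, multiplied by a cut-off function, only show that the bottom of the spectrum of a stable surface is at least $2$. As far as we know, the question has remained open. We show that the answer is negative, and that for $n\ge8$ no curvature assumption at all can give such an estimate.

Our degree count has a parallel in Yang's study of Dirac-harmonic maps \cite{Y}. He splits a twisted spinor into components lying in line bundles and derives a Bochner-type formula for the logarithm of the length of each. Integration counts the zeros, and the degrees then decide which components vanish. We split the normal bundle of a holomorphic curve of genus $\gamma$ into line bundles. On the universal cover, a summand of nonnegative degree less than $\gamma-1$, the degree of the spinor bundle, has a spectral gap. A summand of positive degree admits bounded solutions of the $\db$-equation. The first fact gives stability with room to spare, and the second allows the curve to be transplanted into any manifold at a small scale.

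The paper is arranged as follows. In Section \ref{s2} we write the equations of a disc in $M$, and its second variation, in a moving frame. Section \ref{s3} contains the Bochner-type formula and its two consequences, and Section \ref{s4} applies them to a hyperelliptic curve in $\C^4$. In Section \ref{s5} we prove the main theorems below. Here $D$ is the unit disc with the hyperbolic metric $h=4(1-|z|^2)^{-2}|dz|^2$.

\begin{thm}\label{t1}
For each $n\ge8$ there are constants $r_0,c,C>0$ with the following property. Let $(M^n,g)$ be complete with $|\sec|\le1$, let $\Pi\subset T_pM$ be a $2$-plane, and let $0<r\le r_0$. Then there is a conformal minimal immersion $X:D\to M$ with $X(0)=p$ and $dX(T_0D)=\Pi$, such that
\begin{equation}\label{main}
c\,r^2h\le X^*g\le C r^2h,\qquad Q(s)\ge \frac{c}{r^2}\int_D|s|^2
\end{equation}
for all compactly supported normal fields $s$. In particular, $X$ is complete and stable.
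\end{thm}

After scaling, this applies to every closed manifold of dimension $n\ge8$. Restricting $X$ to large subdiscs shows that $(*)$ fails for every metric on such a manifold, even if the constant may depend on the metric.

\begin{thm}\label{t2}
The round sphere $S^n$ contains a complete stable minimal immersed submanifold of dimension $k$ if $k=2$ and $n\ge8$, or if $k\ge3$ and $n\ge k+7$.
\end{thm}

\begin{thm}\label{t3}
The round sphere $S^4$ contains no complete oriented stable minimal immersed surface.
\end{thm}

We do not decide the case of surfaces in $S^5$, $S^6$ and $S^7$. Our discs are immersed and are not claimed to minimize area. Since the distance in $(*)$ is intrinsic, nothing follows about the filling radius of $M$.

In what follows $R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$, a dot denotes the Euclidean product extended complex bilinearly, and $\|\cdot\|$ is the supremum norm on $(D,h)$. The constants $c,C$ depend only on $n$ and on the fixed curve and bundles under discussion. Background on frame bundles and spinors can be found in \cite{KN} and \cite{Fr}.

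\section{Structure equations and second variation of discs}\label{s2}

Let $M$ be complete. We regard an element of the orthonormal frame bundle $O(M)$ as a linear isometry $e:\R^n\to T_xM$. Denote by $\vartheta$ the canonical form, by $\varpi$ the Levi-Civita connection form, and by $B(\xi)$ the horizontal field with $\vartheta(B(\xi))=\xi$. With $\Omega_e(\xi,\eta)=e^{-1}R(e\xi,e\eta)e$, the structure equations are
\begin{equation}\label{str}
d\vartheta+\varpi\wedge\vartheta=0,\qquad (d\varpi+\varpi\wedge\varpi)(U,V)=\Omega(\vartheta U,\vartheta V).
\end{equation}

Let $\theta$ be a bounded continuous $\R^n$-valued $1$-form on $D$ and let $e_0\in O(M)$. We develop $\theta$ along rays in the sense of Cartan. That is, we define $E:D\to O(M)$ by
\begin{equation}\label{dev}
\frac{d}{dt}E(tz)=B\big(\theta_{tz}(z)\big)\big|_{E(tz)}\quad(0\le t\le1),\qquad E(0)=e_0 .
\end{equation}
The solution exists because $M$ is complete. Define an $\mathfrak{so}(n)$-valued $1$-form by
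\begin{equation}\label{A}
A_z(v)=\int_0^1\Omega_{E(tz)}\big(\theta_{tz}(z),\theta_{tz}(tv)\big)\,dt .
\end{equation}

\begin{pro}\label{p1}
\begin{enumerate}
\item $\|A\|\le C\|\theta\|^2\sup_M|\sec|$.
\item $E$ and $A$ depend continuously on $(\theta,e_0)$ under locally uniform convergence. If $\theta\in C^{l,1/2}_{\rm loc}$, then $E,A\in C^{l,1/2}_{\rm loc}$.
\item If $\theta$ is smooth and $d\theta+A\wedge\theta=0$, then $E^*\vartheta=\theta$ and $E^*\varpi=A$.
\end{enumerate}
\end{pro}

\begin{proof}
The product of the hyperbolic lengths of $z$ and $tv$ at the point $tz$ has integral
\[
\int_0^1\frac{4t|z||v|}{(1-t^2|z|^2)^2}\,dt=\frac{2|z||v|}{1-|z|^2},
\]
which is at most the hyperbolic length of $v$ at $z$. This proves (1). Statement (2) is the usual dependence of an ordinary differential equation on parameters.

For (3), put $\hat\theta=E^*\vartheta$ and $\hat A=E^*\varpi$, and pull all forms back by $(t,\tau)\mapsto t(z+\tau v)$. By \eqref{dev} and \eqref{A},
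\[
\hat\theta(\partial_t)=\theta(\partial_t)=:\xi,\qquad \hat A(\partial_t)=A(\partial_t)=0 .
\]
Set $j=\theta(\partial_\tau)$ and $a=A(\partial_\tau)$, and define $\hat\jmath,\hat a$ likewise. The hypothesis and \eqref{A} give
\[
\partial_tj=\partial_\tau\xi+a\xi,\qquad \partial_ta=\Omega_E(\xi,j).
\]
By \eqref{str}, the pair $(\hat\jmath,\hat a)$ satisfies the same linear system. Both pairs vanish at $t=0$, so they agree at $t=1$.
\end{proof}

In the situation of (3), let $X:D\to M$ be the projection of $E$. Then
\begin{equation}\label{frame}
dX=E\theta,\qquad \nabla(EV)=E(dV+AV)\quad\text{for }V:D\to\R^n .
\end{equation}
Write $\theta=\Phi+\bar\Phi$ with $\Phi$ of type $(1,0)$. By \eqref{frame}, $X$ is a conformal minimal immersion precisely when $\Phi$ has no zeros and
\begin{equation}\label{min}
\Phi\cdot\Phi=0,\qquad \db\Phi+A^{0,1}\Phi=0 .
\end{equation}
Note that the second equation of \eqref{min} says $d\Phi+A\wedge\Phi=0$, so it implies the hypothesis of (3).

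Next let $\theta,\xi:T_zD\to\R^n$ be linear maps with $\theta$ injective. Choose a basis $f_1,f_2$ such that $\theta f_1,\theta f_2$ are orthonormal, and put
\[
q(\theta,\xi)=\Big(\sum_\alpha|(\xi f_\alpha)^\perp|^2+2\det(\xi f_\alpha\cdot\theta f_\beta)\Big)J_\theta .
\]
Here $\perp$ is the projection orthogonal to the image of $\theta$, and $J_\theta$ is the Jacobian of $\theta$ with respect to $h$. Thus $q$ is a quadratic form in $\xi$ that depends smoothly on $\theta$.

Suppose $X$ is minimal and $V:D\to\R^n$ has compact support. The second derivative of area along $\exp(tEV)$ depends only on the normal part of $EV$. The standard formula for it, valid for fields that need not be normal, gives
\begin{equation}\label{sv}
Q\big((EV)^\perp\big)=\int_D\Big(q(\theta,dV+AV)-J_\theta\sum_\alpha\langle R(EV,e_\alpha)e_\alpha,EV\rangle\Big)\,d\mathrm{vol}_h .
\end{equation}
No derivative of $\theta$ or of $A$ occurs in \eqref{sv}.

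\begin{rem}
Part (1) of Proposition \ref{p1} is the familiar fact that bounded $2$-forms on the hyperbolic plane have bounded primitives; compare \cite{G1}.
\end{rem}

\section{Zeros of holomorphic sections and Bochner-type formulas}\label{s3}

Let $\Sigma_0=D/\Gamma$ be a closed hyperbolic surface of genus $\gamma$ with canonical bundle $K$. Bundles on $\Sigma_0$ are lifted to $D$ together with their Hermitian metrics. Since $\Sigma_0$ is compact, the choice of these metrics affects only the constants. For a holomorphic line bundle $L$ on $\Sigma_0$ set
\[
a(L)=\frac{\deg L}{2\gamma-2}.
\]
The spinor bundle $K^{1/2}$ has $a=\frac12$.

\begin{pro}\label{p2}
$L$ has a Hermitian metric for which every local holomorphic section $\sigma$ satisfies
\begin{equation}\label{boch}
\Delta\log|\sigma|=-a(L)
\end{equation}
away from its zeros. The lift of $L$ to $D$ then has a holomorphic frame of length $(1-|z|^2)^{a(L)}$.
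\end{pro}

\begin{proof}
For any metric we have $\Delta\log|\sigma|=-\kappa$, where $\kappa$ is a smooth function on $\Sigma_0$ independent of $\sigma$. Integrate this for a meromorphic section and count its zeros and poles, as in \cite{Y}. We get $\int\kappa=2\pi\deg L$. The area of $\Sigma_0$ is $2\pi(2\gamma-2)$, so $\Delta f=\kappa-a(L)$ has a solution. Multiplying lengths by $e^f$ gives \eqref{boch}.

On $D$ we have $\Delta\log(1-|z|^2)=-1$. Hence $\log|\sigma|-a(L)\log(1-|z|^2)$ is harmonic for any holomorphic frame $\sigma$. It can be made zero by multiplying $\sigma$ by the exponential of a holomorphic function.
\end{proof}

\begin{pro}\label{p3}
If $0\le a(L)<\frac12$, then $\int_D|\db s|^2\ge c\int_D|s|^2$ for all compactly supported sections $s$ of the lift of $L$.
\end{pro}

\begin{proof}
Write $a=a(L)$ and $b=\frac12-a>0$. Pass to the upper half-plane, where \eqref{boch} provides in the same way a holomorphic frame $\sigma$ of length $y^a$. For $s=f\sigma$ put
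\[
I=\int|f_y-if_x|^2y^{2a},\quad I_0=\int|f|^2y^{2a-2},\quad I_1=\int\re(-if_x\bar f)\,y^{2a-1},
\]
all with respect to $dx\,dy$. Up to constant factors, $I$ and $I_0$ are the two sides of the claim. Integration by parts and Hardy's inequality in $y$ give
\[
I=\int(|f_x|^2+|f_y|^2)y^{2a}-2aI_1\ge b^2I_0-2aI_1 .
\]
Since $\int\re(f_y\bar f)y^{2a-1}=bI_0$, we also have
\[
0\le\int\Big|f_y-if_x-\frac{b}{y}f\Big|^2y^{2a}=I-b^2I_0-2bI_1 .
\]
Multiply the first inequality by $2b$ and the second by $2a$, and add. The terms with $I_1$ cancel, leaving $I\ge b^2I_0$.
\end{proof}

\begin{pro}\label{p4}
If $0<a(L)\le1$, there is a linear operator $T$, from bounded continuous $L$-valued $(0,1)$-forms on $D$ to sections of $L$ on $D$, such that:
\begin{enumerate}
\item $\db Tf=f$ weakly and $\|Tf\|\le C\|f\|$;
\item $T$ maps bounded sets to bounded subsets of $C^{0,1/2}_{\rm loc}$;
\item if $\sup_i\|f_i\|<\infty$ and $f_i\to f$ locally uniformly, then $Tf_i\to Tf$ locally uniformly.
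\end{enumerate}
\end{pro}

\begin{proof}
Write $a=a(L)$ and identify sections and forms with their coefficients in the frame of Proposition \ref{p2}. We use the classical weighted Cauchy kernel (compare \cite{BA}):
\[
Tf(z)=\frac1\pi\int_D\frac{f(w)}{z-w}\Big(\frac{1-|w|^2}{1-z\bar w}\Big)^2d^2w .
\]
Suppose $|f(w)|\le(1-|w|^2)^{-a-1}$. The substitution $w=(z-\omega)/(1-\bar z\omega)$ bounds the integral of the absolute value of the integrand by
\[
(1-|z|^2)^{-a}\int_D\frac{(1-|\omega|^2)^{1-a}}{|\omega|\,|1-\bar z\omega|^{3-2a}}\,d^2\omega
\le 2(1-|z|^2)^{-a}\int_D\frac{d^2\omega}{|\omega|\,|1-\bar z\omega|^{2-a}} .
\]
Here we used $1-|\omega|^2\le2|1-\bar z\omega|$ and $a\le1$. The last integral is bounded independently of $z$, because $|1-\bar z\omega|\ge\max(1-|\omega|,|z-\omega|)$ and $a>0$. This gives the estimate in (1).

The weight in the kernel is holomorphic in $z$ and equals $1$ at $z=w$, so $\db Tf=f$. Statement (2) follows from (1) and the interior $W^{1,4}$ estimate for $\db$. In (3), dominated convergence gives pointwise convergence, and (2) makes it locally uniform.
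\end{proof}

\section{The normal bundle of a hyperelliptic curve}\label{s4}

From now on $\Sigma_0$ is the curve $v^2=u^{10}-1$, of genus $4$. Let $H=u^*\mathcal O(1)$, a line bundle of degree $2$. Then
\begin{equation}\label{slopes}
a(\mathcal O)=0,\qquad a(H)=\tfrac13,\qquad a(KH^{-1})=\tfrac23,\qquad a(K)=1 .
\end{equation}
The four components of $\varphi=(1,u,u^2,u^3)\,du/v$ are holomorphic forms without a common zero. Fix $n\ge8$ and let
\[
F=\int\varphi:D\to\C^4\subset\C^4\oplus\R^{n-8}=\R^n .
\]
This is a holomorphic immersion, and $\theta_0=dF$ descends to $\Sigma_0$. The $(1,0)$-part $\Phi_0$ of $\theta_0$ is a nowhere vanishing holomorphic section of $K\otimes\C^n$ with $\Phi_0\cdot\Phi_0=0$. Let $\langle\varphi\rangle\subset\Sigma_0\times\C^4$ be the line bundle spanned by $\varphi$, and put
\[
N=\C^4/\langle\varphi\rangle,\qquad \mathcal T=\{\Psi\in K\otimes\C^n:\Psi\cdot\Phi_0=0\}.
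\]

\begin{pro}\label{p5}
As holomorphic bundles on $\Sigma_0$,
\[
N\cong H^{\oplus3},\qquad \mathcal T\cong K^{\oplus(n-4)}\oplus(KH^{-1})^{\oplus3}.
\]
\end{pro}

\begin{proof}
Over $[s:t]\in\C P^1$ consider the map $\mathcal O^{\oplus4}\to\mathcal O(1)^{\oplus3}$ given by $\xi\mapsto(s\xi_{j+1}-t\xi_j)_{j=0,1,2}$. At each point its kernel is spanned by $(s^3,s^2t,st^2,t^3)$, so it is onto. Pulling back by $u$ gives the first isomorphism.

Write $\C^n=W\oplus\overline W\oplus\C^{n-8}$, where $W\cong\C^4$ is the $i$-eigenspace of the complex structure $J$ of $\C^4$. The space $W$ is isotropic, the dot product identifies $\overline W$ with $W^*$, and $\Phi_0\in K\otimes W$ corresponds to $\varphi$. Hence $\mathcal T=K\otimes(W\oplus N^*\oplus\C^{n-8})$.
\end{proof}

By \eqref{slopes} and Proposition \ref{p5}, Proposition \ref{p3} holds for $N$ and Proposition \ref{p4} holds for $\mathcal T$.

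\begin{pro}\label{p6}
There is $c_0>0$ such that every compactly supported $V:D\to\R^n$ normal to $F$ satisfies
\[
\int_Dq(\theta_0,dV)\,d\mathrm{vol}_h\ge c_0\int_D(|V|^2+|dV|^2)\,d\mathrm{vol}_h .
\]
\end{pro}

\begin{proof}
Write $V=V'+V''\in\C^4\oplus\R^{n-8}$, and let $\omega(\xi,\eta)=J\xi\cdot\eta$. Take $f_1,f_2$ as in Section \ref{s2} with $\theta_0f_2=J\theta_0f_1$, and put $\xi_\alpha=dV'(f_\alpha)$. The determinant in $q$ equals $\omega(\xi_1^\top,\xi_2^\top)$, so
\[
J_{\theta_0}^{-1}q(\theta_0,dV)=|(\xi_1+J\xi_2)^\perp|^2+2\omega(\xi_1,\xi_2)+\sum_\alpha|dV''(f_\alpha)|^2 .
\]
The middle term contributes $2\int(V')^*\omega=0$; this is Simons' formula \cite{S} for complex submanifolds. The first term is comparable to $|\db V'|^2$, where $V'$ is viewed as a section of $N$. Proposition \ref{p3}, applied to $H$ and to $\mathcal O$, now yields
\[
\int q(\theta_0,dV)\ge c\int|V|^2 .
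\]
The second fundamental form of $F$ is bounded, so $|(dV)^\top|\le C|V|$. Therefore $q(\theta_0,dV)\ge c|dV|^2-C|V|^2$ pointwise. A convex combination of the two inequalities proves the claim.
\end{proof}

\begin{rem}
For such a curve in $\C^m$, the normal bundle has degree $2\gamma-2$ and rank $m-1$. The average of $a$ over its summands is then $1/(m-1)$, which is below $\frac12$ only for $m\ge4$. This is the origin of the dimension $8$. Deformations of holomorphic curves were used by Arezzo, Micallef and Pirola \cite{AM,AMP} to find non-holomorphic stable surfaces in flat spaces. There the Jacobi operator is studied on the closed curve, where it has a kernel. Passing to the universal cover removes the kernel.
\end{rem}

\section{Proof of main theorems}\label{s5}

\begin{proof}[Proof of Theorem \ref{t1}]
Replace $g$ by $r^{-2}g$, so that $|\sec|\le r^2$. By scaling, it suffices to prove \eqref{main} for the new metric with the factors $r^{\pm2}$ omitted.

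\emph{Step 1. Isotropic forms near $\Phi_0$.} Writing $\Phi_0=\phi\,dz$ locally, define a smooth section of $K^{-1}\otimes\C^n$ over $\Sigma_0$ by $\zeta=|\phi|^{-2}\bar\phi\,\partial_z$. Then $\zeta\cdot\zeta=0$ and $\zeta\cdot\Phi_0=1$. The map
\[
P:K\otimes\C^n\to\mathcal T,\qquad P\eta=\eta-(\eta\cdot\Phi_0)\zeta,
\]
is a projection whose kernel consists of the multiples of $\zeta$.

Let $\mathcal B_\delta$ be the set of continuous sections $\Psi$ of $\mathcal T$ over $D$ with $\|\Psi\|\le\delta$. For small $\delta$ we have $|\zeta\cdot\Psi|\le\frac12$, and we set
\begin{equation}\label{Phi}
\mu=\frac{\Psi\cdot\Psi}{2(1+\zeta\cdot\Psi)},\qquad \Phi=\Phi_0+\Psi-\mu\zeta,\qquad \theta=\Phi+\bar\Phi .
\end{equation}
It follows that
\begin{equation}\label{null}
\Phi\cdot\Phi=0,\qquad \Phi\cdot\zeta=1+\zeta\cdot\Psi\ne0,\qquad \|\mu\|\le C\delta^2,\qquad \|\theta-\theta_0\|\le C\delta .
\end{equation}

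Let $\Pi_0=\theta_0(T_0D)$, and choose a frame $e_*$ at $p$ with $e_*\Pi_0=\Pi$. For planes $\Pi'$ near $\Pi_0$, choose $U(\Pi')\in O(n)$ depending continuously on $\Pi'$, with $U(\Pi')\Pi'=\Pi_0$. Let $E$ and $A$ be given by \eqref{dev} and \eqref{A} with initial frame $e_0=e_*U(\theta(T_0D))$. By Proposition \ref{p1}(1),
\begin{equation}\label{Asmall}
\|A\|\le Cr^2 .
\end{equation}

\emph{Step 2. A fixed point.} With the operator $T$ of Proposition \ref{p4} for $\mathcal T$, define
\[
\mathcal F(\Psi)=TP\big(\mu\,\db\zeta-A^{0,1}\Phi\big).
\]
By \eqref{null} and \eqref{Asmall}, $\|\mathcal F(\Psi)\|\le C_1(\delta^2+r^2)$. Take $\delta=2C_1r^2$. For $r\le r_0$ with $r_0$ small, $\mathcal F$ maps $\mathcal B_\delta$ into itself.

Give the continuous sections of $\mathcal T$ the topology of locally uniform convergence. Then $\mathcal B_\delta$ is a closed convex subset of a Fr\'echet space. The map $\mathcal F$ is continuous by Propositions \ref{p1}(2) and \ref{p4}(3), and its image is relatively compact by Proposition \ref{p4}(2). The Schauder--Tychonoff theorem gives a fixed point $\Psi$. It satisfies
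\begin{equation}\label{fix}
\db\Psi=P\big(\mu\,\db\zeta-A^{0,1}\Phi\big).
\end{equation}

\emph{Step 3. The minimal immersion.} We know that $\Psi\in C^{0,1/2}_{\rm loc}$. If $\Psi\in C^{l,1/2}_{\rm loc}$, then so is the right side of \eqref{fix}, by Proposition \ref{p1}(2), and hence $\Psi\in C^{l+1,1/2}_{\rm loc}$. Thus $\Psi$, $\theta$, $E$ and $A$ are smooth.

Put $\rho=\db\Phi+A^{0,1}\Phi$. Since $\Phi_0$ is holomorphic, $\mathcal T$ is a holomorphic subbundle, and $P$ annihilates multiples of $\zeta$, we get from \eqref{Phi} and \eqref{fix}
\[
P\rho=\db\Psi-P(\mu\,\db\zeta)+P(A^{0,1}\Phi)=0 .
\]
So $\rho$ is a multiple of $\zeta$. On the other hand $\Phi\cdot\rho=0$, because $\Phi\cdot\Phi=0$ and $A$ is skew-symmetric. As $\Phi\cdot\zeta\ne0$, we conclude that $\rho=0$.

Hence \eqref{min} holds and Proposition \ref{p1}(3) applies. The projection $X$ of $E$ is a conformal minimal immersion with $X(0)=p$ and
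\[
dX(T_0D)=e_0\theta(T_0D)=\Pi .
\]
Its induced metric $\theta\cdot\theta$ is comparable to $h$ by \eqref{null}. This is the first estimate in \eqref{main}.

\emph{Step 4. Stability.} Let $s$ be a compactly supported normal field along $X$. As $\theta$ is close to $\theta_0$, the normal space of $F$ at each point projects isomorphically onto the orthogonal complement of the image of $\theta$. So $s=(EV)^\perp$ for a compactly supported $V$ normal to $F$, and $|s|\le|V|$.

In $h$-orthonormal frames, the values of $\theta_0$ form a compact set of injective maps. Therefore \eqref{null} and \eqref{Asmall} give
\[
|q(\theta,dV+AV)-q(\theta_0,dV)|\le Cr^2(|V|^2+|dV|^2).
\]
The curvature term in \eqref{sv} is at most $Cr^2|V|^2$ in absolute value. By Proposition \ref{p6},
\[
Q(s)\ge(c_0-Cr^2)\int_D(|V|^2+|dV|^2)\,d\mathrm{vol}_h\ge c\int_D|s|^2
\]
once $r_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
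The case $k=2$ is contained in Theorem \ref{t1}. Let $k\ge3$, $\rho_1^2=2/k$ and $\rho_2^2=(k-2)/k$. Since $n-k+1\ge8$, Theorem \ref{t1} gives, after scaling, a complete stable minimal immersion $X:D\to S^{n-k+1}(\rho_1)$. Taking $r$ small in \eqref{main} and using the Poincar\'e inequality of $h$, we may assume that
\begin{equation}\label{poin}
\int_D|\nabla f|^2\ge2k\int_Df^2
\end{equation}
for compactly supported $f$, in the induced metric. Define
\[
Y:D\times S^{k-2}(\rho_2)\to S^n,\qquad Y(z,w)=(X(z),w).
\]
The induced metric is the complete product metric, and $\Delta Y=-kY$. So $Y$ is minimal.

The normal bundle of $Y$ is the sum of the normal bundle of $X$ and the line spanned by the parallel unit field $\nu=(\rho_2X/\rho_1,-\rho_1w/\rho_2)$. We have $|\II_\nu|^2=k$. For $s$ normal to $X$ we have $\langle\II_s,\II_\nu\rangle=0$, because $\II_s$ is trace-free on $TD$ and $\II_\nu$ is a multiple of the metric there. The curvature term in \eqref{Q} is $k|s|^2$ for both $X$ and $Y$. Dropping the derivatives in $w$, we obtain
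\[
Q_Y(s+f\nu)\ge\int_{S^{k-2}(\rho_2)}\Big(Q_X\big(s(\cdot,w)\big)+\int_D\big(|\nabla_Df|^2-2kf^2\big)\Big)\,dw ,
\]
which is nonnegative by \eqref{poin}.
\end{proof}

For the last theorem we recall some standard facts (see \cite{Fr}). The half-spinor bundles $\Sp^\pm$ of $S^4$ have rank $2$. Each has a parallel volume form and a parallel antilinear map $j$ with $j^2=-1$, $|jy|=|y|$ and $jy\perp y$. The complexified tangent bundle is $\Sp^+\otimes\Sp^-$, with conjugation $j\otimes j$. Its isotropic vectors are the tensors $a\otimes b$, and Clifford multiplication by $a\otimes b$ maps $\Sp^+$ into $\C b$.

A section $y$ of $\Sp^-$ is a twistor spinor if $\nabla_Vy=V\cdot\psi$ for some section $\psi$ of $\Sp^+$, the dot now denoting Clifford multiplication. In that case $jy$ is a twistor spinor too. For $p\in S^4$, take a unit Killing spinor that lies in $\Sp^+$ at $p$. Its $\Sp^-$-part $y_p$ is a twistor spinor with
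\begin{equation}\label{yp}
|y_p|=\sin\big(\tfrac12\operatorname{dist}(p,\cdot)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose $X:\Sigma\to S^4$ is such a surface, with $\Sigma$ connected. In a local complex coordinate $z$, write $X_z=a\otimes b$. Since $\nabla_{\bar z}X_z=0$, the line bundles $\ell^+=\C a$ and $\ell^-=\C b$ are preserved by $\nabla_{\bar z}$. Their orthogonal complements $m^\pm=j\ell^\pm$ are then preserved by $\nabla_z$.

Give these four line bundles the projected connections. The volume forms identify $m^\pm$ with $(\ell^\pm)^{-1}$, and $\ell^+\otimes\ell^-=T^{1,0}\Sigma$. Hence
\begin{equation}\label{dual}
m^+\otimes m^-\cong K_\Sigma
\end{equation}
holomorphically, and isometrically up to a constant factor. The bundle $m^+\otimes\ell^-$ is a parallel summand of the complexified normal bundle. For complex normal fields, the second variation takes the form used in \cite{M,MM}:
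\begin{equation}\label{cx}
Q(s)=4\int_\Sigma\big(|\nabla^\perp_{\bar z}s|^2-|(\nabla_zs)^\top|^2\big)\,d^2z-2\int_\Sigma|s|^2 .
\end{equation}

Let $\pi:\Sp^-\to\ell^-$ be the orthogonal projection, and define $\beta:\ell^-\to m^-$ by $\beta t=(1-\pi)\nabla_zt$. Let $y$ be a twistor spinor. Since $X_{\bar z}=ja\otimes jb$, we have $\nabla_{\bar z}y\in m^-$, and so
\[
\pi\nabla_{\bar z}(\pi y)=-\pi\nabla_{\bar z}\big((1-\pi)y\big)=\beta^*(1-\pi)y .
\]
For a compactly supported section $\sigma$ of $m^+$ put $s_i=\sigma\otimes\pi y_i$, where $y_1=y$ and $y_2=jy$. With $\sigma_{\bar z}$ the covariant derivative in $m^+$,
\[
\nabla^\perp_{\bar z}s_i=\sigma_{\bar z}\otimes\pi y_i+\sigma\otimes\beta^*(1-\pi)y_i,\qquad (\nabla_zs_i)^\top=\sigma\otimes\beta\pi y_i .
\]
The components of $y_1,y_2$ in a unitary basis of $\ell^-\oplus m^-$ form $|y|$ times a unitary matrix. The cross terms therefore cancel when we sum over $i$:
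\[
\sum_i|\nabla^\perp_{\bar z}s_i|^2=|y|^2\big(|\sigma_{\bar z}|^2+|\beta|^2|\sigma|^2\big),\qquad
\sum_i|(\nabla_zs_i)^\top|^2=|y|^2|\beta|^2|\sigma|^2 .
\]
Also $\sum_i|s_i|^2=|y|^2|\sigma|^2$. Stability and \eqref{cx} now give
\begin{equation}\label{weight}
\int_\Sigma|y|^2|\sigma|^2\le\int_\Sigma|y|^2|\db\sigma|^2 .
\end{equation}
By \eqref{yp}, $|y_p|^2+|y_{-p}|^2=1$, so \eqref{weight} also holds without the weight. Exchanging the two chiralities, we obtain
\begin{equation}\label{gap}
\int_\Sigma|\tau|^2\le\int_\Sigma|\db\tau|^2
\end{equation}
for all compactly supported sections $\tau$ of $m^-$.

Fix $x\in\Sigma$. Let $\sigma_0$ be a compactly supported section of $m^+$, smooth away from $x$ and meromorphic near $x$ with a simple pole. Then $\alpha=\db\sigma_0$ extends smoothly by zero across $x$. By \eqref{dual} and \eqref{gap}, the functional $\db\tau\mapsto\int\alpha\wedge\tau$ is well defined and bounded in $L^2$. The Riesz theorem gives an $L^2$ section $\sigma_1$ of $m^+$ with $\db\sigma_1=\alpha$, and $\sigma_1$ is smooth by ellipticity. Thus $\sigma=\sigma_0-\sigma_1$ is holomorphic on $\Sigma\setminus\{x\}$, has a simple pole at $x$, and is square integrable away from $x$.

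Take $y=y_{X(x)}$. By \eqref{yp}, the function $|y||\sigma|$ is bounded near $x$, belongs to $L^2(\Sigma)$, and is not identically zero. Use a logarithmic cut-off at $x$ and completeness at infinity. This gives compactly supported functions $0\le\eta_i\le1$ on $\Sigma\setminus\{x\}$, tending to $1$ pointwise, with
\[
\int_\Sigma|\nabla\eta_i|^2|y|^2|\sigma|^2\to0 .
\]
Applying \eqref{weight} to $\eta_i\sigma$ gives $\int_\Sigma|y|^2|\sigma|^2=0$, a contradiction.
\end{proof}

\end{document}
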